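\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{times}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\rth{\mathbb{R}^3}
\def\ve{\varepsilon}
\def\be{\mathbf{e}}
\def\cD{\mathcal{D}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Area}{\operatorname{Area}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assertion}[theorem]{Assertion}
\newenvironment{proof}{\smallskip\noindent{\it Proof.}\hskip \labelsep}
{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}

\begin{document}
\title{Riemann surfaces that are omitted by\\ properly embedded minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A properly embedded minimal surface of finite genus in $\rth$ is conformally a compact Riemann surface with a countable closed set removed. We prove that in every sufficiently large genus, a nonempty open set of compact Riemann surfaces never arises in this way, whichever points are removed. The obstruction is that the theta function of the compactification has no zeros on two complementary real subtori of the Jacobian. This holds in every genus. It follows from a Liouville theorem for holomorphic spinors, which we prove on all properly embedded minimal surfaces, with no assumption on topology, curvature or area growth.

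\vspace{.3cm}

\noindent{\it Mathematics Subject Classification:} Primary 53A10, Secondary 14H42, 53C27

\noindent{\it Key words and phrases:} Embedded minimal surface, conformal structure, finite type, holomorphic spinor, theta function, moduli space.
\end{abstract}

\section{Introduction.}

Let $M\subset\rth$ be a properly embedded minimal surface\footnote{Minimal surfaces are connected and without boundary, and each carries a chosen unit normal $N$. We write $B(R)$ for the open ball of radius $R$ about the origin.} of finite genus $g$. Then $M$ is conformally the complement of a countable closed set in a compact Riemann surface $\Mb$, which we call the {\it compactification} of $M$. This is the outcome of work by Collin, Meeks, Rosenberg, P\'erez, Ros, Bernstein and Breiner; see Theorem~\ref{structure}. The study of annular ends of finite type by Meeks and P\'erez~\cite{mp1} is one of its steps.

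It remains to ask which compact Riemann surfaces occur. For immersions there is no restriction: Alarc\'on and L\'opez~\cite{al} proved that every open Riemann surface has a proper conformal minimal immersion into $\rth$. For embeddings there are restrictions on the set of points removed, such as the L\'opez--Ros theorem~\cite{lr}. To our knowledge, however, no compact Riemann surface was known to be excluded. Our main result excludes an open subset of the moduli space $\mathcal{M}_g$.

\begin{theorem}\label{main}
For every sufficiently large $g$ there is a nonempty open set $\mathcal{U}_g\subset\mathcal{M}_g$ with the following property. If $C\in\mathcal{U}_g$, then no domain of genus $g$ in $C$ is conformally equivalent to a properly embedded minimal surface in $\rth$.
\end{theorem}

Complete embedded minimal surfaces of finite topology are proper, by Colding and Minicozzi~\cite{cm}. Hence if $C\in\mathcal{U}_g$, then no surface obtained by removing finitely many points from $C$ has a complete conformal minimal embedding into $\rth$.

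A count of parameters suggests such a statement, but does not prove it. The dimension of the space of embedded surfaces of finite total curvature is computed in~\cite{pr} only at nondegenerate points. It grows with the number of ends, and the bound on that number in~\cite{mpr3} is not explicit. We use instead a property of $\Mb$ in which the ends play no role. Put $e(z)=\exp(2\pi i z)$, and let
\[
\theta(z)=\theta(z,\Omega)=\sum_{n\in\Z^g}e\left(\tfrac12\, n\cdot\Omega n-n\cdot z\right),\qquad z\in\C^g,
\]
be the theta function of a period matrix $\Omega$.

\begin{theorem}\label{theta}
Let $M\subset\rth$ be a properly embedded minimal surface of finite genus $g\geq1$. Then $H_1(\Mb,\Z)$ has a symplectic basis whose period matrix $\Omega$ satisfies
\[
\theta(x,\Omega)\neq0\quad\text{and}\quad\theta(\Omega x,\Omega)\neq0\qquad\text{for all }x\in\R^g .
\]
\end{theorem}

The spinor bundle $S$ of a minimal surface is a Hermitian holomorphic square root of its canonical bundle; we recall it in Section~\ref{prelim}. Theorem~\ref{theta} comes from the next result, in which the topology is arbitrary.

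\begin{theorem}\label{liouville}
Let $M\subset\rth$ be a properly embedded minimal surface, let $W$ be the closure of a component of $\rth-M$, and let $L$ be a flat Hermitian line bundle over $W$. If $\psi$ is a holomorphic section of $S\otimes L$ over $M$ and
\begin{equation}\label{growth}
\liminf_{R\to\infty}\ \frac1R\int_{M\cap B(R)}|\psi|^2\,dA=0,
\end{equation}
then $\psi=0$.
\end{theorem}

It is classical that the spin structure of a closed embedded surface is even; see Pinkall~\cite{pi} and Kusner and Schmitt~\cite{ks}. This parity was recently used for genus-one helicoids in~\cite{jlxy}. Parity is a topological condition, whereas Theorem~\ref{theta} constrains the conformal structure. The proof of Theorem~\ref{liouville} is a weighted version of the method of Hijazi, Montiel and Zhang~\cite{hm,hmz}, who combined the spinorial Reilly formula with a local boundary condition on compact mean convex domains. Theta functions without zeros on a real torus are familiar from the theory of real curves~\cite[Chapter VI]{fay}. The degeneration of $\theta$ to a finite exponential sum, used in Section~\ref{secmain}, is also classical~\cite{fay,mum}.

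We have not tried to optimize the genus in Theorem~\ref{main}, and we do not determine the full set of compactifications.

\section{Preliminaries on minimal surfaces, theta functions and spinors.}\label{prelim}

We first collect the known results that we need.

\begin{theorem}\label{structure}
Let $M\subset\rth$ be a nonflat properly embedded minimal surface of finite genus.
\begin{enumerate}
\item $M$ is conformally $\Mb-E$, where $\Mb$ is compact and $E$ is countable and closed.
\item After a rotation, $dx_3+i\,dx_3^*$ extends meromorphically to $\Mb$. Either all its poles are simple, or $E$ is one point and the pole there is double.
\item $M$ has bounded Gaussian curvature, and the area of $M$ in unit balls of $\rth$ is uniformly bounded.
\end{enumerate}
\end{theorem}

If $M$ has finitely many ends and at least two, it has finite total curvature by Collin~\cite{co}, and the classical theory~\cite{os} applies. For one end see~\cite{bb,mp2,mr1}, and for infinitely many ends see~\cite{mpr1,mpr2}. The area bound follows from the curvature bound and the regular neighborhood theorem of Meeks and Rosenberg~\cite{mr2}.

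Let $C$ be a compact Riemann surface with symplectic basis $a_j,b_j$ and period matrix $\Omega$. The point $z=x+\Omega y$ of the Jacobian, $x,y\in\R^g$, corresponds to a flat Hermitian line bundle $L_z$. Up to sign conventions, its holonomy is $e(-y_j)$ along $a_j$ and $e(x_j)$ along $b_j$. We call $z$ a {\it half-period} if $x,y\in\frac12\Z^g$.

\begin{theorem}[Riemann; see~\cite{fay,mum}]\label{riemann}
The zero set of $\theta$ is invariant under $\Z^g+\Omega\Z^g$ and contains every half-period with $4x\cdot y$ odd. For each holomorphic square root $\kappa$ of the canonical bundle of $C$ there is a half-period $z_0$ such that $\kappa\otimes L_z$ has a nonzero holomorphic section if and only if $\theta(z_0+z)=0$.
\end{theorem}

For four distinct points of $\C$, the cross ratio
\[
[p,q;p',q']=\frac{(p-p')(q-q')}{(p-q')(q-p')}
\]
is different from $0$ and $1$.

\begin{theorem}[Schottky; see~{\cite[Chapter 5]{bbeim}}]\label{schottky}
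Fix distinct points $p_1,q_1,\dots,p_g,q_g\in\C$. For small $\lambda_1,\dots,\lambda_g>0$, the M\"obius transformations with fixed points $p_j,q_j$ and multipliers $\lambda_j$ uniformize a compact Riemann surface of genus $g$. As $\max\lambda_j\to0$, its period matrix in a suitable basis has convergent off-diagonal entries, and
\[
e(\Omega_{jj})/\lambda_j\to1,\qquad e(\Omega_{jk})\to[p_j,q_j;p_k,q_k]\quad(j\neq k).
\]
\end{theorem}

We now turn to spinors. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices and put $\sigma(v)=\sum v_j\sigma_j$. Then $\sigma(v)$ is Hermitian and $\sigma(v)\sigma(w)=v\cdot w+i\sigma(v\times w)$. The operator $D=\sum\sigma_j\partial_j$ on $\C^2$-valued functions satisfies $D^2=\Delta$. Everything below applies equally to sections of $\C^2\otimes L$, for $L$ flat and Hermitian.

Let $\Sigma\subset\rth$ be a surface with unit normal $\nu$ and mean curvature $H=\operatorname{div}_\Sigma\nu$. With $v_1,v_2$ a positive orthonormal tangent frame, define
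\[
\cD=\sigma(\nu)\big(\sigma(v_1)\partial_{v_1}+\sigma(v_2)\partial_{v_2}\big)
=i\big(\sigma(v_2)\partial_{v_1}-\sigma(v_1)\partial_{v_2}\big),\qquad \cD_0=\cD-\tfrac H2 .
\]
Along $\Sigma$ we have $\sigma(\nu)D=\partial_\nu+\cD$. Stokes' theorem for the one-form $v\mapsto\langle\sigma(v)\psi,\phi\rangle$ shows that $\cD$ and $\cD_0$ are symmetric when $\Sigma$ is closed. Moreover $\cD(\sigma(\nu)\psi)=H\sigma(\nu)\psi-\sigma(\nu)\cD\psi$. Hence $\cD_0$ anticommutes with $\sigma(\nu)$, and so it exchanges the two eigenbundles of $\sigma(\nu)$.

The {\it spinor bundle} of a minimal surface $M$ is $S=\ker(\sigma(N)-1)\subset M\times\C^2$; compare~\cite{ks}. For $\psi\in S$, the form $\omega_\psi(v)=\det(\psi,\sigma(v)\psi)$ has type $(1,0)$, and $|\omega_\psi(v)|=|\psi|^2|v|$. The map $\psi\mapsto\omega_\psi$ makes $S$ a square root of the canonical bundle, and this defines its holomorphic structure. Since $d\omega_\psi(v_1,v_2)=-2i\det(\psi,\cD_0\psi)$ and $\cD_0\psi\perp\psi$, holomorphic sections satisfy $\cD_0\psi=0$. This equation is the same for $\nu=N$ and for $\nu=-N$.

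\begin{theorem}[see~\cite{bar,hm,hmz}]\label{bvp}
Let $U\subset\rth$ be a smooth compact region with outer normal $\nu$, and let $L$ be a flat Hermitian line bundle over $U$. Along $\partial U$, write $\Psi=\Psi'+\Psi''$ for the decomposition into the two eigenbundles of $\sigma(\nu)$, taken in either order. For each smooth section $\phi$ of the first eigenbundle there is a unique smooth section $\Psi$ of $\C^2\otimes L$ over $U$ with $D\Psi=0$ and $\Psi'=\phi$. It satisfies
\begin{equation}\label{equal}
\int_{\partial U}|\Psi''|^2=\int_{\partial U}|\Psi'|^2 .
\end{equation}
\end{theorem}

The usual proof is unaffected by $L$. The boundary condition (the MIT bag condition) is elliptic, and its adjoint prescribes $\Psi''$. If $D\Psi=0$, then the vector field with components $\langle\sigma_j\Psi,\Psi\rangle$ is divergence free, which gives~\eqref{equal}. So a solution of either homogeneous problem is harmonic and vanishes on $\partial U$. Thus the kernel and the cokernel are zero.

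\section{The proof of Theorem~\ref{liouville}.}

The main point is an extension estimate whose constant does not depend on $M$.

\begin{assertion}\label{extension}
Let $\psi$ be any holomorphic section of $S\otimes L$. For each $R>0$ there is a smooth section $\Psi$ of $\C^2\otimes L$ over $W\cap B(R)$ whose orthogonal projection to $S\otimes L$ along $M\cap B(R)$ is $\psi$, and
\[
\int_{W\cap B(R)}|\nabla\Psi|^2\leq\frac{10}R\int_{M\cap B(2R)}|\psi|^2 .
\]
\end{assertion}

\begin{proof}
Choose $T\in(2R,3R)$ such that $\partial B(T)$ is transverse to $M$, and let $\rho(x)=1-|x|^2/T^2$. We first round the edge of $W\cap\overline{B(T)}$.

Let $f_1$ be a smooth function with $W=\{f_1\leq0\}$ and $M=\{f_1=0\}$, whose gradient does not vanish on $M$. Let $f_2=|x|^2-T^2$. Let $m_\ve$ be a regularized maximum of two variables. Thus $m_\ve$ is smooth and convex, its partial derivatives are nonnegative with sum one, $\max\leq m_\ve\leq\max+\ve$, and $m_\ve=\max$ where the variables differ by at least $\ve$. Put $U=\{m_\ve(f_1,f_2)\leq0\}$.

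The part of $\partial U$ outside $M\cup\partial B(T)$ lies within distance $O(\ve)$ of $M\cap\partial B(T)$. There the gradient of $m_\ve(f_1,f_2)$ is a convex combination of $\nabla f_1$ and $\nabla f_2$, so it is bounded away from zero by transversality. Its Hessian is bounded below independently of $\ve$, by convexity. On this part of $\partial U$, therefore, $H$ is bounded below and $0\leq\rho\leq O(\ve)$. On the rest of $\partial U$ we have $\rho H=0$. So for small $\ve$, the region $U\subset W\cap\overline{B(T)}$ is smooth, it agrees with $W$ in $B(2R)$, and
\[
\rho H\geq-1/R\quad\text{on }\partial U .
\]

Take a cutoff function $0\leq f\leq1$ with compact support in $B(2R)$, equal to $1$ on $B(R)$, with $|\nabla f|\leq2/R$. Extend $\phi=f\psi$ by zero to $\partial U$. It is a section of one eigenbundle of $\sigma(\nu)$. Let $\Psi$ be given by Theorem~\ref{bvp}.

We have $\Delta|\Psi|^2=2|\nabla\Psi|^2$ in $U$. On $\partial U$ we have $\partial_\nu\Psi=-\cD\Psi$, and so
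\[
\partial_\nu|\Psi|^2=-H|\Psi|^2-2\re\langle\cD_0\phi,\Psi''\rangle-2\re\langle\cD_0\Psi'',\phi\rangle .
\]
Green's formula and the symmetry of $\cD_0$ give
\begin{align*}
2\int_U\rho|\nabla\Psi|^2={}&\int_U|\Psi|^2\Delta\rho-\int_{\partial U}(\rho H+\partial_\nu\rho)|\Psi|^2\\
&-2\re\int_{\partial U}\langle\rho\,\cD_0\phi+\cD_0(\rho\phi),\Psi''\rangle .
\end{align*}
Let $I=\int_{M\cap B(2R)}|\psi|^2$. By~\eqref{equal}, $\int_{\partial U}|\Psi''|^2\leq I$ and $\int_{\partial U}|\Psi|^2\leq2I$. The first term on the right is nonpositive. Since $|\nabla\rho|\leq1/R$ on $U$, the second is at most $4I/R$. Since $\cD_0\psi=0$, we have $|\cD_0\phi|\leq2|\psi|/R$ and $|\cD_0(\rho\phi)|\leq3|\psi|/R$, so the third is at most $10I/R$. Finally $\rho\geq\frac34$ on $B(R)$, and the assertion follows.
\end{proof}

Now assume~\eqref{growth}. Let $O\subset W$ be the intersection of $W$ with a small ball centered on $M$, and trivialize $L$ over $O$. Assertion~\ref{extension} gives extensions $\Psi_k$ with $\int_O|\nabla\Psi_k|^2\to0$. By the Poincar\'e and trace inequalities, there are constants $c_k\in\C^2$ with $\Psi_k-c_k\to0$ in $L^2(M\cap O)$.

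Let $P=\frac12(1+\sigma(N))$ be the projection to $S$. Then $Pc_k\to\psi$ in $L^2(M\cap O)$. The sections $Pc$ form a finite dimensional space, so $\psi=Pc$ on $M\cap O$ for some $c\in\C^2$. Hence
\[
2|\psi|^2=|c|^2+N\cdot a,\qquad\text{where } a_j=\langle\sigma_jc,c\rangle\text{ and }|a|=|c|^2 .
\]
Both sides are real analytic, so this holds on all of $M$.

If $M$ is a plane, then $|\psi|$ is constant and~\eqref{growth} gives $\psi=0$. Otherwise the monotonicity formula gives $\delta>0$ with $\Area(M\cap B(R))\geq(1+\delta)\pi R^2$ for large $R$. By the divergence theorem,
\[
\Big|\int_{M\cap B(R)}N\cdot a\,\Big|=\Big|\int_{W\cap\partial B(R)}\frac xR\cdot a\,\Big|\leq\pi R^2|a| .
\]
Therefore $2\int_{M\cap B(R)}|\psi|^2\geq\delta\pi R^2|c|^2$ for large $R$, and~\eqref{growth} forces $c=0$. This proves Theorem~\ref{liouville}.

\section{The proof of Theorem~\ref{theta}.}

Let $W_+$ and $W_-$ be the closures of the two components of $\rth-M$. By the Mayer--Vietoris sequence, $H_1(M)\to H_1(W_+)\oplus H_1(W_-)$ is an isomorphism, with integer coefficients. So if $Z_\pm$ is the kernel of $H_1(M)\to H_1(W_\pm)$, then
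\[
H_1(M)=Z_+\oplus Z_-,\qquad H_1(M)/Z_\pm\cong H_1(W_\pm).
\]
Two cycles on $M$ that bound on the same side have intersection number zero. Thus the images $\Lambda_\pm$ of $Z_\pm$ in $H_1(\Mb)$ are isotropic, and together they generate $H_1(\Mb)$. It follows that each has rank $g$, and that there is a symplectic basis with $a_j\in\Lambda_+$ and $b_j\in\Lambda_-$.

In this basis and for $x\in\R^g$, the holonomy of $L_x$ is trivial on $\Lambda_+$, so $L_x|_M$ extends as a flat bundle to $W_+$. In the same way $L_{\Omega x}|_M$ extends to $W_-$.

\begin{assertion}\label{spin}
$S$ extends to a square root $\overline S$ of the canonical bundle of $\Mb$.
\end{assertion}

\begin{proof}
Let $\kappa$ be any such square root. Over $M$, the bundles $S$ and $\kappa$ differ by a homomorphism $H_1(M)\to\{\pm1\}$. We must show that it factors through $H_1(\Mb)$, that is, that it is trivial on each smooth Jordan curve $\beta\subset M$ that bounds a disk in $\Mb$.

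Let $T$ be the unit tangent of $\beta$. The $(1,0)$-form along $\beta$ that takes the value $1$ on $T$ has no continuous square root in $\kappa$, because $T$ turns once around the disk. A square root in $S$ is the same as a closed lift to $SU(2)$ of the loop of frames $(T,N\times T,N)$. Now $\beta$ bounds a properly embedded subsurface of $M$, which misses the push-off of $\beta$ along $N$. So these two curves have linking number zero. For an embedded curve with a framing of even linking number, the loop of frames is nontrivial in $\pi_1(SO(3))$, as it is for a plane circle; see~\cite{pi}. Hence there is no square root in $S$ either.
\end{proof}

\begin{assertion}\label{small}
Let $L$ be a flat Hermitian line bundle over $\Mb$. Every holomorphic section $\psi$ of $\overline S\otimes L$ satisfies~\eqref{growth} on $M$.
\end{assertion}

\begin{proof}
The measure $\mu=|\psi|^4dA=\frac i2\,\omega_\psi\wedge\overline{\omega_\psi}$ is smooth on $\Mb$. Rotate $M$ as in Theorem~\ref{structure}, and put $M_j=M\cap\{j\leq x_3\leq j+1\}$. For large $|j|$, the set $M_j$ lies near the poles of $dx_3+i\,dx_3^*$.

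At a simple pole, $x_3=c\log|z|+O(1)$ with $c\neq0$, and the contribution to $\mu(M_j)$ decays exponentially. A double pole is the only pole, so it has no residue, and $x_3=\re(1/z)$ in a suitable coordinate. The set $\{\re(1/z)\geq j\}$ is a disk of diameter $1/j$ for $j>0$, and similarly for negative levels. So in this case $\mu(M_j)=O(|j|^{-3})$. In both cases
\[
\sum_{j\in\Z}\mu(M_j)^{1/2}<\infty .
\]
By item~3 of Theorem~\ref{structure}, there is a constant $A$ with $\Area(M_j\cap B(R))\leq A^2R^2$ for all $j$ and all $R\geq1$. For each fixed $R_0$, the Cauchy--Schwarz inequality now gives
\[
\limsup_{R\to\infty}\frac1R\int_{M\cap B(R)}|\psi|^2\leq A\sum_{j\in\Z}\mu\big(M_j-B(R_0)\big)^{1/2}.
\]
The right side tends to zero as $R_0\to\infty$, by dominated convergence.
\end{proof}

By Theorem~\ref{liouville} and Assertion~\ref{small}, the bundles $\overline S\otimes L_x$ and $\overline S\otimes L_{\Omega x}$ have no nonzero holomorphic sections for $x\in\R^g$. Let $z_0=x_0+\Omega y_0$ be the half-period of $\overline S$ in Theorem~\ref{riemann}. Then $\theta$ has no zeros on $z_0+\R^g$ or on $z_0+\Omega\R^g$. If $y_0\notin\Z^g$, the first set contains a half-period with $4x\cdot y$ odd. If $x_0\notin\Z^g$, so does the second. Hence $z_0$ is a lattice point, and Theorem~\ref{theta} is proved.

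\begin{remark}\label{anybasis}
{\rm We will apply Theorem~\ref{riemann} to the same bundles in an {\it arbitrary} symplectic basis. The conclusion is then as follows. There are a point $u_0\in\{0,\frac12\}^{2g}$ and complementary rational subspaces $V_+,V_-\subset\R^g\times\R^g$, Lagrangian for the form $x\cdot y'-x'\cdot y$, such that $\theta(x+\Omega y)\neq0$ for all $(x,y)\in u_0+V_\pm$.}
\end{remark}

\section{The proof of Theorem~\ref{main}.}\label{secmain}

We must find Riemann surfaces for which all of the infinitely many choices in Remark~\ref{anybasis} fail. They will lie near a certain rational curve with $g$ nodes, which we now construct.

Choose distinct points $P_\alpha,Q_\alpha\in\C$ for $1\leq\alpha\leq20$. For $\alpha\neq\beta$, define $\omega_{\alpha\beta}\in\C/\Z$ by $e(\omega_{\alpha\beta})=[P_\alpha,Q_\alpha;P_\beta,Q_\beta]$. We require that for any five distinct indices $\alpha,\beta,\gamma_1,\gamma_2,\gamma_3$, the elements
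\begin{equation}\label{dense}
w_h=(\omega_{\alpha\gamma_h},\omega_{\beta\gamma_h}),\quad h=1,2,3,\quad\text{generate a dense subgroup of }\C^2/\Z^2 .
\end{equation}
Almost every choice of points has this property. Indeed, almost every triple in $\C^2/\Z^2$ generates a dense subgroup, by Kronecker's theorem. Also, the holomorphic map $(P_\gamma,Q_\gamma)\mapsto(\omega_{\alpha\gamma},\omega_{\beta\gamma})$ has nonzero Jacobian almost everywhere, because the functions $\frac1{z-P_\alpha}-\frac1{z-Q_\alpha}$ and $\frac1{z-P_\beta}-\frac1{z-Q_\beta}$ are not proportional.

For $c\neq0,1$ and $\xi\in\C^2$, put
\[
F_c(\xi)=1+e(\xi_1)+e(\xi_2)+c\,e(\xi_1+\xi_2).
\]
A zero of a map from a real plane to $\C$ is {\it nondegenerate} if the differential is invertible there. By degree theory, any continuous map that is uniformly close enough to it near that point also has a zero.

\begin{assertion}\label{uniform}
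There are an integer $N_0\geq1$ and $\delta_0>0$ with the following property. Let $\alpha,\beta,\gamma_1,\gamma_2,\gamma_3$ be distinct, and let $\ell_1,\ell_2\subset\C$ be real affine lines that meet $[0,1]$. Then there are integers $d_1,d_2,d_3\in[-N_0,N_0]$ such that $F_c(\,\cdot+w)$ has a nondegenerate zero on $\ell_1\times\ell_2$ whenever
\[
|c-e(\omega_{\alpha\beta})|<\delta_0\quad\text{and}\quad\operatorname{dist}\Big(w,\sum d_hw_h\Big)<\delta_0 .
\]
\end{assertion}

\begin{proof}
On the curve $F_c=0$, with $t=e(\xi_2)$, one computes
\[
\frac{\partial_1F_c}{\partial_2F_c}=\frac{(1+t)(1+ct)}{(c-1)t}.
\]
This is not constant. So for given $\ell_1,\ell_2$, there is a point of the curve at which $dF_c$ is invertible on the direction plane of $\ell_1\times\ell_2$. Take $c=e(\omega_{\alpha\beta})$. By~\eqref{dense}, translates of $\ell_1\times\ell_2$ by elements $\sum d_hw_h$ pass arbitrarily close to this point modulo $\Z^2$. By the implicit function theorem, one of them contains a nondegenerate zero. This zero persists under small changes of $c$, of the translation and of the lines. Since the set of admissible pairs of lines is compact, the assertion follows.
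\end{proof}

The constants $N_0$ and $\delta_0$ do not depend on $g$. Let $m=\lceil\sqrt g\,\rceil$, and fix any $g$ so large that
\begin{equation}\label{large}
g/20>100m+32N_0+4 .
\end{equation}
Divide $\{1,\dots,g\}$ into twenty {\it classes}, each with at most $g/20+1$ elements. Within each class, give the indices distinct labels $(a,b)\in\{1,\dots,m\}^2$. If $j$ has class $\alpha$ and label $(a,b)$, put
\[
p_j=P_\alpha+\ve a+\eta b,\qquad q_j=Q_\alpha+\ve b+\eta a,
\]
where $0<\eta\ll\ve\ll1$. Let $c_{jk}=[p_j,q_j;p_k,q_k]$. We fix $\ve$ so small that the following holds for all small $\eta$: if $j,k$ lie in different classes $\alpha,\beta$, then
\begin{equation}\label{close}
|c_{jk}-e(\omega_{\alpha\beta})|<\delta_0,\qquad\operatorname{dist}\Big(\frac{\log c_{jk}}{2\pi i},\omega_{\alpha\beta}\Big)<\frac{\delta_0}{6N_0}.
\end{equation}

Define a $g\times g$ matrix $G$ as follows. If $j,k$ lie in the same class, $G_{jk}\in\{0,1,2\}$ is the number of positions in which their labels agree. Otherwise $G_{jk}=0$. This is the Gram matrix of $g$ vectors in $\R^{40m}$, so
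\[
\operatorname{rank}G\leq40m,\qquad G_{jj}=2,\qquad G_{jk}\in\{0,1\}\quad(j\neq k).
\]
Put $s=-\frac1{2\pi}\log\eta$. As $\eta\to0$,
\[
Y^\infty_{jk}:=-\tfrac1{2\pi}\log|c_{jk}|=sG_{jk}+O(1)\qquad(j\neq k).
\]
We fix $\eta$ so small that
\begin{equation}\label{approx}
|Y^\infty_{jk}-sG_{jk}|<\frac s{g+2}\qquad(j\neq k).
\end{equation}

Suppose now, seeking a contradiction, that compactifications of properly embedded minimal surfaces are dense in $\mathcal{M}_g$. We approximate the surfaces in Theorem~\ref{schottky} by such compactifications. This gives a sequence of them whose period matrices $\Omega$ have convergent off-diagonal entries and satisfy, with $Y=\im\Omega$ and $t_j=Y_{jj}$,
\[
e(\Omega_{jk})\to c_{jk}\quad(j\neq k),\qquad t_1\to\infty,\qquad t_{j+1}/t_j\to\infty .
\]
We omit the index of the sequence and pass to subsequences freely.

Apply Remark~\ref{anybasis} to each surface. The projections of $V_+$ and $V_-$ to the $y$-factor together span $\R^g$. So one of these two subspaces, call it $V$, has a projection $\Pi$ of dimension $r\geq g/2$, and
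\begin{equation}\label{nozero}
\theta(x+\Omega y)\neq0\qquad\text{for }(x,y)\in u_0+V .
\end{equation}
We may assume that $r$ and $u_0=(x_0,y_0)$ are constant along the sequence. The subspace $V$ may vary.

At the point $x+\Omega y$, the term of $\theta$ with index $n$ has modulus $e^{\pi y\cdot Yy}e^{-\pi E_y(n)}$, where $E_y(n)=(y-n)\cdot Y(y-n)$. We say that $n$ {\it dominates} at $y$ if this modulus exceeds the sum of the moduli of all the other terms. For $w=y-n$ bounded and $d\in\Z^g$,
\begin{equation}\label{energy}
E_y(n+d)-E_y(n)=\sum_jt_jd_j(d_j-2w_j)+O(|d|^2).
\end{equation}
If $|w_j|\leq\frac12-\delta$ for all $j$, the sum is at least $2\delta t_1|d|^2$. So for each $\delta>0$, far enough along the sequence,
\begin{equation}\label{round}
n\text{ dominates at }y\quad\text{whenever }\max_j|y_j-n_j|\leq\tfrac12-\delta .
\end{equation}

\begin{assertion}\label{blocks}
Along a subsequence, $\Pi$ is constant and has a basis of vectors with entries $0,\pm1$ and pairwise disjoint supports. After translating $u_0$ by an integer vector, we have $y_0\in\Pi$, and every $n$ that dominates at a point of $\Pi$ belongs to $\Pi$.
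\end{assertion}

\begin{proof}
Let $A=y_0+\Pi$. Since $V$ is Lagrangian, it contains $\Pi^\perp\times\{0\}$. Take $h\in\Pi^\perp\cap\Z^g$. By~\eqref{nozero}, the loop $\tau\mapsto\theta(x+\tau h+\Omega y)$, $0\leq\tau\leq1$, has the same winding number about $0$ for all $(x,y)\in u_0+V$. If $n$ dominates at $y$, this number is $-n\cdot h$. As $\Pi$ is rational, we obtain:
\begin{equation}\label{winding}
\text{if $n$ and $n'$ dominate at points of $A$, then $n-n'\in\Pi$.}
\end{equation}

If the coordinate $y_j$ is constant on $A$, then its value is an integer. Otherwise $u_0$ and $u_0+(\frac12\be_j,0)$ would be half-periods of opposite parity in $u_0+V$, contrary to~\eqref{nozero}. Here $\be_j$ is the $j$-th standard basis vector.

Each nonconstant coordinate is uniformly distributed modulo $1$ on the torus $A/(\Pi\cap\Z^g)$. So for $\delta=1/(4g)$, the hypothesis of~\eqref{round} holds for some $n=n(y)$ on at least half of this torus. There the map $y\mapsto y-n(y)$ is injective and preserves $r$-dimensional volume. By~\eqref{winding}, its image lies in the intersection of $[-\frac12,\frac12]^g$ with a single translate of $\Pi$. Hence the covolume of $\Pi\cap\Z^g$ is bounded in terms of $g$. Only finitely many rational subspaces satisfy such a bound, so we may assume that $\Pi$ is constant.

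Now $\delta$ in~\eqref{round} can be taken arbitrarily small. Call the hyperplanes $y_j\in\frac12+\Z$ of $A$ the {\it walls} of $j$. By~\eqref{winding}, the nearest integer points to any two points of $A$ off the walls differ by an element of $\Pi$.

Suppose $y_j$ is not constant on $A$, and cross a wall of $j$ at a generic point. The nearest integer point changes by a vector $v\in\Pi$ with entries $0,\pm1$. We have $v_k\neq0$ exactly when this hyperplane is also a wall of $k$. In that case $y_k$ is a nonzero multiple of $y_j$ on $\Pi$. Conversely, if $y_k=\lambda y_j$ on $\Pi$ with $\lambda\neq0$, then $v_k=\lambda v_j\neq0$. So the support of $v$ is the set of all $k$ for which $y_k$ is a nonzero multiple of $y_j$ on $\Pi$. Choosing one $v$ for each of these sets gives the required basis.

For $k$ in the support of $v$, the function $y_k-v_kv_jy_j$ is constant on $A$, and on the wall it is an integer. Hence $A$ contains an integer point, and after a translation $A=\Pi$. Since $0$ dominates at $y=0$, the last claim follows from~\eqref{winding}.
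\end{proof}

We call the basis vectors in Assertion~\ref{blocks} {\it blocks}. Let $r_1$ and $r_2$ be the numbers of blocks whose support has one and two elements. Counting supports gives $r_1+2r_2+3(r-r_1-r_2)\leq g$, and so
\begin{equation}\label{count}
2r_1+r_2\geq3r-g\geq g/2 .
\end{equation}

\begin{assertion}\label{pairs}
$r_2\leq200m$.
\end{assertion}

\begin{proof}
Let $v=f_j+f_k$ be a block, with $f_j=\pm\be_j$, $f_k=\pm\be_k$ and $j<k$. We claim that $(Gv')_j\neq0$ for at most two blocks $v'\neq v$. If not, then~\eqref{approx} gives
\begin{equation}\label{strong}
\sum_{v'\neq v}\Big|\sum_{l\neq j}Y^\infty_{jl}v'_l\Big|>2|Y^\infty_{jk}| .
\end{equation}
Put $\tau=(t_jt_k)^{-1/2}$, so that $\tau t_j\to0$ and $\tau t_k\to\infty$. Consider the point
\[
y=\big(\tfrac12+\tau\big)v+y'\in\Pi,\qquad y'=\sum_{v'\neq v}\pm\tfrac14v',
\]
with the signs chosen so that each summand contributes nonpositively to $\lim f_j\cdot Yy'$. Then
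\[
E_y(v)-E_y(f_k)=-2\tau t_j+(1-2\tau)f_j\cdot Yf_k-2f_j\cdot Yy',
\]
which has a positive limit by~\eqref{strong}.

Next apply~\eqref{energy} with $n=f_k$. The summand with index $k$ is at least $2\tau t_kd_k^2$. The summand with index $l\neq j,k$ is at least $\frac12t_ld_l^2$. The summand with index $j$ is $-2\tau t_j$ if $d_j\be_j=f_j$, and is at least $\frac14t_jd_j^2$ otherwise. Hence $(E_y(f_k+d)-E_y(f_k))/|d|^2\to\infty$ uniformly for $d\notin\{0,f_j\}$. So $f_k$ eventually dominates at $y$. As $f_k\notin\Pi$, this contradicts Assertion~\ref{blocks}, and the claim holds.

Write $j(v)$ for the smaller index in a two-element block $v$. Consider the $r_2\times r_2$ matrix with entries $(Gv')_{j(v)}$, indexed by these blocks. Its rank is at most $40m$. Its diagonal entries $\pm2\pm G_{jk}$ are nonzero, and each row has at most two other nonzero entries. Join $v$ to $v'$ if either of the two corresponding off-diagonal entries is nonzero. Every subgraph of this graph has a vertex of degree at most four, so the graph can be colored with five colors. The largest color class gives a nonsingular diagonal submatrix of size at least $r_2/5$. Thus $r_2/5\leq40m$.
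\end{proof}

Call an index $j$ {\it free} if $\be_j\in\Pi$. There are $r_1$ free indices. By~\eqref{count}, Assertion~\ref{pairs} and~\eqref{large},
\[
r_1\geq g/4-100m>4(g/20+1)+32N_0 .
\]
So there are five classes $\alpha,\beta,\gamma_1,\gamma_2,\gamma_3$ that each contain at least $2N_0$ free indices. Choose a free index $j$ of class $\alpha$ and a free index $k$ of class $\beta$. Let $I'$ consist of $2N_0$ free indices from each class $\gamma_h$, and let $I=I'\cup\{j,k\}$. We will find a zero of $\theta$ that contradicts~\eqref{nozero}, with $y$ in the coordinate subspace $\R^I\subset\Pi$.

For each surface in the sequence, choose an affine map $y\mapsto x(y)$ on $\R^I$ with $(x(y),y)\in u_0+V$. Put $z=x(y)+\Omega y$ and
\[
\zeta_l=\tfrac12\Omega_{ll}-z_l,\qquad u_l=\im\zeta_l=\tfrac12t_l-(Yy)_l\qquad(l\in I).
\]
Since $Y$ is positive definite, $u=(u_l)$ is a system of affine coordinates on $\R^I$. We regard $\theta(z)$ and $\zeta$ as functions of $u$. By~\eqref{nozero}, $\theta(z)$ never vanishes.

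If $u$ stays bounded, then $y$ is bounded, and so is $\im z_l$ for $l\notin I$. For $l\in I$ we have $\frac12\Omega_{ll}n_l^2-n_lz_l=\frac12\Omega_{ll}n_l(n_l-1)+n_l\zeta_l$. Hence only the terms in which $n$ is the indicator of a subset of $I$ survive in the limit. That is,
\begin{equation}\label{soliton}
\theta(z)=\sum_{J\subset I}T_J+o(1),\qquad T_J=\prod_{\substack{l,l'\in J\\ l<l'}}c_{ll'}\ \prod_{l\in J}e(\zeta_l),
\end{equation}
uniformly for $u$ in bounded sets. Note that $|e(\zeta_l)|=e^{-2\pi u_l}$.

Let $K_{ll'}=\partial\re\zeta_l/\partial u_{l'}$. These real constants need not be bounded along the sequence.

\begin{assertion}\label{decouple}
If $l\neq l'$, then $K_{ll'}/\sqrt{1+K_{ll}^2}\to0$.
\end{assertion}

\begin{proof}
Suppose the absolute value of the quotient is at least $\delta>0$ along a subsequence. Start at the point $u$ with $u_l=0$ and all other coordinates equal to a large number $R$. Vary only $u_l$ and $u_{l'}$. On this plane, $\zeta_l$ is an affine bijection onto $\C$. A displacement of $\zeta_l$ of length at most $1$ changes $u_l$ by at most $1$ and $u_{l'}$ by at most $1/\delta$.

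The starting value of $\zeta_l$ is real. So these displacements cover a disk of radius $\frac14$ centered at a zero of $1+e(\zeta_l)$. On this disk,~\eqref{soliton} gives $\theta(z)=1+e(\zeta_l)+O(e^{-2\pi R})+o(1)$. If we first fix $R$ large and then go far along the sequence, $\theta(z)$ has a zero. This is a contradiction.
\end{proof}

Let $J_0\subset I'$ consist of $N_0$ indices from each class $\gamma_h$, and put
\[
\xi_1=\zeta_j+\sum_{l\in J_0}\Omega_{jl},\qquad\xi_2=\zeta_k+\sum_{l\in J_0}\Omega_{kl}.
\]
Then $\im\xi_1$, $\im\xi_2$ and $(u_l)_{l\in I'}$ are affine coordinates, and
\begin{equation}\label{plane}
\begin{aligned}
\re\xi_1-K_{jj}\im\xi_1&=s_1+K_{jk}\im\xi_2+\textstyle\sum_{l\in I'}K_{jl}u_l,\\
\re\xi_2-K_{kk}\im\xi_2&=s_2+K_{kj}\im\xi_1+\textstyle\sum_{l\in I'}K_{kl}u_l,
\end{aligned}
\end{equation}
for some real constants $s_1,s_2$. Adding an integer vector to $x(y)$ does not change $\theta(z)$, so we may assume $s_1,s_2\in[0,1]$. Along a subsequence, the lines $\re\xi_1-K_{jj}\im\xi_1=s_1$ and $\re\xi_2-K_{kk}\im\xi_2=s_2$ converge to lines $\ell_1,\ell_2$ that meet $[0,1]$.

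Divide the two equations~\eqref{plane} by $\sqrt{1+K_{jj}^2}$ and $\sqrt{1+K_{kk}^2}$, and use Assertion~\ref{decouple}. We see that for {\it any} fixed values of $(u_l)_{l\in I'}$, the real plane in $\C^2$ described by $\xi=(\xi_1,\xi_2)$ converges to the same plane $\ell_1\times\ell_2$.

Let $d_1,d_2,d_3$ be given by Assertion~\ref{uniform} for these lines. By adding or deleting $|d_h|$ indices of class $\gamma_h$, change $J_0$ into a set $J\subset I'$ with $N_0+d_h$ indices of that class. Put
\[
w=\lim\Big(\sum_{l\in J}(\Omega_{jl},\Omega_{kl})-\sum_{l\in J_0}(\Omega_{jl},\Omega_{kl})\Big).
\]
By~\eqref{close}, $w$ lies within $\delta_0$ of $\sum d_hw_h$, and $c_{jk}$ lies within $\delta_0$ of $e(\omega_{\alpha\beta})$. So $F_{c_{jk}}(\,\cdot+w)$ has a nondegenerate zero on $\ell_1\times\ell_2$.

Now set $u_l=-R$ for $l\in J$ and $u_l=R$ for $l\in I'-J$. The leading terms in~\eqref{soliton} are those indexed by $J$, $J\cup\{j\}$, $J\cup\{k\}$ and $J\cup\{j,k\}$. Thus, uniformly for bounded $\xi$,
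\[
\theta(z)/T_J=F_{c_{jk}}(\xi+w)+O(e^{-2\pi R})+o(1).
\]
Fix $R$ large and go far along the sequence. Then $\theta(z)$ has a zero, which contradicts~\eqref{nozero}.

Hence the compactifications are not dense in $\mathcal{M}_g$. Let $\mathcal{U}_g$ be the complement of their closure.

Finally, suppose that a properly embedded minimal surface $M$ is conformally a domain of genus $g$ in a compact Riemann surface $C$ of genus $g$. We then have an injective holomorphic map $\Mb-E\to C$. Such a map extends injectively across any isolated singularity. Since every nonempty closed subset of $E$ has an isolated point, it extends to all of $\Mb$. So $C\cong\Mb$ and $C\notin\mathcal{U}_g$. This completes the proof of Theorem~\ref{main}.

\end{document}
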